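\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\X}{\mathbb X}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\g}{\mathfrak g}
\newcommand{\su}{\mathfrak{su}(2)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}

\title{Darboux superposition and the Calabi--Yau problem\\ in three-dimensional space forms}
\author{Claude}
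\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we solve the conformal Calabi--Yau problem for minimal surfaces in hyperbolic three-space and in the three-sphere. More generally, we treat surfaces of constant mean curvature $H$ in any space form of curvature $\kappa\ne-H^2$. Every conformal immersion of this kind, defined on a compact bordered Riemann surface, is a uniform limit of complete ones bounded by Jordan curves. In particular, hyperbolic three-space contains complete bounded minimal surfaces. The proof rests on an asymptotic gauge identity along the boundary, which resembles the superposition principle for minimal Darboux transformations. The same method gives proper minimal surfaces in hyperbolic three-space of every bordered conformal type. It also shows that every open Riemann surface is conformal to a complete surface of mean curvature one in Euclidean three-space, and to a complete minimal surface in the three-sphere.
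\end{abstract}

\section{Introduction}
The Calabi--Yau problem concerns minimal surfaces that are complete and yet lie in a bounded region. Nadirashvili~\cite{Na} found the first such surface in $\R^3$ by repeated use of the L\'opez--Ros deformation. Ferrer, Mart\'in and Meeks~\cite{FMM} obtained examples of every open orientable topological type. Alarc\'on and Forstneri\v c~\cite{AF} gained control of the conformal structure through approximate solutions of Riemann--Hilbert problems. With Drinovec Drnov\v sek and L\'opez~\cite{ADFL}, they proved that every conformal minimal immersion of a compact bordered Riemann surface into $\R^n$ is a uniform limit of complete ones bounded by Jordan curves; see also~\cite{AFL}.

A Riemannian manifold in which this approximation theorem holds is said to have the \emph{Calabi--Yau property}. Forstneri\v c~\cite{F1} raised the question of which manifolds have it, and proved a version for superminimal surfaces in self-dual Einstein four-manifolds. In hyperbolic three-space $\mathbb H^3$, there are complete bounded surfaces of mean curvature one~\cite{MUY,AF}, and complete surfaces of mean curvature one with any open conformal type~\cite{ACH}. All these surfaces are projections of holomorphic curves in finite-dimensional manifolds. No such description is available for minimal surfaces in $\mathbb H^3$ or $\mathbb S^3$, or for surfaces of nonzero constant mean curvature in $\R^3$. To our knowledge the problem has been open in these cases, and not even one complete bounded minimal surface in $\mathbb H^3$ was known. The non-proper minimal planes of~\cite{CMT}, for example, are unbounded.

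These surfaces do have a representation by loop groups, due to Dorfmeister, Pedit and Wu~\cite{DPW}; see~\cite{DIK} for $\mathbb H^3$. Locally, its linear system is the one that governs the minimal Darboux transformations~\cite{MRT,HH} of a minimal surface in $\R^3$. To keep a surface bounded, one must therefore control the Darboux transforms for a whole annulus of parameters after each of infinitely many large deformations. A related construction appears in the work of Takeshita and Yasumoto~\cite{TY} on the superposition of two minimal Darboux transformations. There the new surface is found by algebra alone, and it acquires a planar end where the two transformed Gauss maps coincide. Thus superposition moves a surface arbitrarily far along a plane, while its effect on the solutions of the linear system remains explicit for every parameter (Proposition~\ref{prop:super}).

We add to the spinor a term that peaks along the whole boundary. A gauge identity like that of superposition then holds up to an error with small integral. This pushes the boundary of a surface of constant mean curvature along an arbitrary family of small umbilic discs, and increases its intrinsic radius (Theorem~\ref{thm:boundary}). The periods can be closed without any nondegeneracy assumption (Lemma~\ref{lem:periods}).

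Iteration proves the Calabi--Yau property for constant mean curvature $H$ in every space form of curvature $\kappa\ne-H^2$ (Theorem~\ref{thm:CY}). Hence every ball of $\mathbb H^3$ or $\mathbb S^3$ contains complete minimal surfaces of every bordered conformal type (Corollary~\ref{cor:bounded}). We also obtain proper minimal immersions into $\mathbb H^3$ of every bordered conformal type (Theorem~\ref{thm:proper}). Earlier results prescribe the topology in $\mathbb H^3$~\cite{MW}, or the conformal type in $\mathbb H^4$~\cite{F2}. Finally, Theorem~\ref{thm:open} gives complete bounded examples of every open orientable topological type and, if $H^2+\kappa>0$, complete examples of every open conformal type. For minimal surfaces in $\R^3$, the last statement is due to Alarc\'on and L\'opez~\cite{AL}.

The remaining sections are arranged as follows. Section~\ref{sec:prelim} puts the superposition formula in matrix form and recalls the loop group representation. Section~\ref{sec:boundary} solves the period problem and proves the superposition principle along the boundary. Section~\ref{sec:examples} constructs the complete examples.

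\section{Preliminaries}\label{sec:prelim}
In this section, we first describe the superposition of~\cite{TY} by a gauge transformation. We then recall how linear systems of the same form produce surfaces of constant mean curvature.

For a column $v=(v_1,v_2)^T$, put $v^\flat=(-v_2,v_1)$, so that $v^\flat w=\det(v,w)$. The matrix $vv^\flat$ is nilpotent, its operator norm is $\|vv^\flat\|=|v|^2$, and
\[
(Bv)(Bv)^\flat=(\det B)\,B\,vv^\flat B^{-1}
\]
for invertible $B$. We write $e=(1,0)^T$ and $E=ee^\flat=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

Throughout, $M$ is a connected compact Riemann surface with nonempty smooth boundary and interior $M^\circ$. We regard it as a domain in a slightly larger open Riemann surface, and fix a smooth metric on it. \emph{Holomorphic on $M$} means smooth on $M$ and holomorphic on $M^\circ$.

We use the Runge--Mergelyan theorem in the following form~\cite{Bi}, \cite[Chapter~1]{AFL}. Let $S$ be a compact subset of an open Riemann surface whose complement has finitely many relatively compact components, and choose a point in each of them. Then every function continuous on $S$ and holomorphic in its interior is a uniform limit on $S$ of meromorphic functions with poles only at the chosen points.

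\subsection{Minimal Darboux transformations and their superposition}
Consider a minimal surface in $\R^3$ with Weierstrass data $(g,\eta)$, where $\eta=-dz/g_z$. The Gauss maps of its minimal Darboux transforms with parameter $t$ solve the Riccati equation $d\hat g=-t(\hat g-g)^2\eta$; see~\cite{MRT,HH}. Put
\begin{equation}\label{eq:linear}
\sigma=(g,1)^T,\qquad \xi=t\,\sigma\sigma^\flat\eta,\qquad d\Phi=\Phi\xi .
\end{equation}
Then $\hat g$ is the quotient of the components of a solution of $d\Psi=-\xi\Psi$. These solutions are the linear combinations of the columns of $\Phi^{-1}$, so $\Phi$ records all Darboux transforms at once.

For two matrix-valued one-forms $\xi,\hat\xi$ and a matrix function $C$, define the \emph{defect}
\begin{equation}\label{eq:defect}
\mathcal D(\xi,\hat\xi,C)=\hat\xi\,(1-tC)-(1-tC)\,\xi-t\,dC .
\end{equation}
If $d\Phi=\Phi\xi$ and $d\hat\Phi=\hat\Phi\hat\xi$, then
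\begin{equation}\label{eq:gauge}
d\bigl(\hat\Phi\,(1-tC)\,\Phi^{-1}\bigr)=\hat\Phi\,\mathcal D(\xi,\hat\xi,C)\,\Phi^{-1}.
\end{equation}
The next proposition restates the superposition formula of~\cite{TY} in terms of the classical Darboux matrix~\cite{GHZ}.

\begin{proposition}[cf.~\cite{TY}]\label{prop:super}
Let $g_1,g_2$ be Darboux transforms of $g$ with distinct nonzero parameters $t_1,t_2$, and let $\sigma_j=(g_j,1)^T$. Put
\begin{equation}\label{eq:super}
\hat\sigma=\sigma+h\sigma_2,\qquad
h=\frac{t_1-t_2}{t_2}\,\frac{g_1-g}{g_1-g_2},\qquad
C=\frac1{t_1}+\frac{t_1-t_2}{t_1t_2}\,\frac{\sigma_2\sigma_1^\flat}{g_1-g_2}.
\end{equation}
Then $\hat\xi=t\,(t_2/t_1)\,\hat\sigma\hat\sigma^\flat\eta$ is the form~\eqref{eq:linear} of the superposed surface, and $\mathcal D(\xi,\hat\xi,C)=0$.
\end{proposition}
\begin{proof}
With $\Delta=t_2(g_2-g)-t_1(g_1-g)$, the Weierstrass data of $\hat\xi$ are
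\[
g+(t_2-t_1)\frac{(g_1-g)(g_2-g)}{\Delta}
\qquad\text{and}\qquad
\frac{\Delta^2\,\eta}{t_1t_2(g_1-g_2)^2},
\]
in agreement with~\cite[Section~3]{TY}. Since $\hat\sigma=t_1C\sigma$, we have $\hat\xi=C\xi C^{-1}$. Let $\Psi_j$ be a solution of the linear system at $t=t_j$ that is parallel to $\sigma_j$. Differentiating $C\Psi_j=\Psi_j/t_j$ for $j=1,2$ gives $t\,dC=\hat\xi-\xi$. These two identities imply $\mathcal D=0$.
\end{proof}

\begin{remark}[Planar ends]\label{rem:end}
Where $g_1=g_2\ne g$, the superposed surface has an embedded planar end~\cite{TY}. There $h$ and $C$ have simple poles, and the residue of $C$ is a multiple of the nilpotent matrix $\sigma_2\sigma_2^\flat$. Thus adding a large multiple of a spinor $\tau$ to $\sigma$ is matched by a gauge $1-tC$ whose dominant part lies along $\tau\tau^\flat$. A similar pattern appears in Section~\ref{sec:boundary}.
\end{remark}

\subsection{Surfaces of constant mean curvature and their potentials}
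Let $\X$ be the complete simply connected three-manifold of constant curvature $\kappa$, and let $H\in\R$. An \emph{$H$-immersion} is a smooth conformal immersion of a Riemann surface into $\X$ with mean curvature $H$ with respect to the oriented normal. We always assume that
\[
c:=H^2+\kappa\ne0,
\]
and rescale $\X$ so that $c=\pm1$. Minimal surfaces in $\mathbb H^3$ have $c=-1$.

Identify $\R^3$ with $\su$ so that the bracket is the cross product. Then $\X=\mathcal G/SU(2)$ with base point $o$, where $\mathcal G$ is $SU(2)\times SU(2)$, $SU(2)\ltimes\su$ or $SL(2,\C)$ according as $\kappa>0$, $\kappa=0$ or $\kappa<0$. We write an element of the Lie algebra of $\mathcal G$ as a pair $(\Omega,\theta)\in\su^2$ of an infinitesimal rotation and translation. For a fixed root $\sqrt\kappa$, this pair stands for $(\Omega+\sqrt\kappa\,\theta,\Omega-\sqrt\kappa\,\theta)$ if $\kappa>0$, and for $\Omega+\sqrt\kappa\,\theta$ if $\kappa<0$.

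A \emph{frame} of a map $f$ is a map $\mathcal F$ into $\mathcal G$ with $f=\mathcal Fo$. Write
\[
\mathcal F^{-1}d\mathcal F=\bigl(\Omega,\ \ii(\phi+\phi^*)\bigr),
\]
where $\phi$ is a $(1,0)$-form with values in $\mathfrak{sl}(2,\C)$. Then $f$ is a conformal immersion exactly when $\phi$ is nilpotent and nowhere zero, and its line element is $2\|\phi\|$. Let $H_f$ be its mean curvature, and put $P=\phi\wedge\phi^*+\phi^*\wedge\phi$. The structure equations are
\[
d\Omega+\Omega\wedge\Omega=\kappa P,\qquad
d\phi+[\Omega\wedge\phi]=-H_fP,\qquad
d\phi^*+[\Omega\wedge\phi^*]=H_fP .
\]
Consequently the form
\begin{equation}\label{eq:alpha}
\alpha=\Omega+(t-H)\phi-(ct^{-1}-H)\phi^*
\end{equation}
satisfies $d\alpha+\alpha\wedge\alpha=(H-H_f)(t+ct^{-1}-2H)P$. It is flat for all $t\in\C^*$ exactly when $H_f=H$.

Put $t_\pm=H\pm\ii\sqrt\kappa$, so that $t_+t_-=c$, and fix $\rho>\max|t_\pm|\ge1$. Let $\mathcal A$ be the Banach algebra of Laurent series $\sum a_kt^k$ with finite norm $\sum|a_k|\rho^{|k|}$. Let $\mathcal A_-$ be the subalgebra of series without positive powers. We use the Banach Lie groups
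\[
\Lambda=SL(2,\mathcal A),\qquad
\Lambda_-=SL(2,\mathcal A_-),\qquad
\Lambda_\R=\{F\in\Lambda:F(t)F(c/\bar t)^*=1\},
\]
with Lie algebras $\g,\g_-,\g_\R$. For a vector or matrix over $\mathcal A_-$, the subscript $0$ denotes its constant coefficient. The Runge--Mergelyan theorem applies to $\mathcal A_-$-valued functions, since truncation of the series converges uniformly on compact subsets of $\mathcal A_-$.

The Sym--Bobenko formulas~\cite{Bo} define a homomorphism $\mathcal S:\Lambda_\R\to\mathcal G$ by
\[
\mathcal S(F)=\bigl(F(t_+),F(t_-)\bigr),\qquad
\bigl(F,\ \ii\,\partial_tF\,F^{-1}\bigr)\big|_{t=H},\qquad F(t_+)
\]
in the three cases. In each case,
\begin{equation}\label{eq:sym}
\mathcal S_*(a+tb-ct^{-1}b^*)=\bigl(a+H(b-b^*),\ \ii(b+b^*)\bigr),
\qquad a\in\su,\ b\in\mathfrak{sl}(2,\C).
\end{equation}
In particular, $\mathcal S$ is onto and $\mathcal S_*\alpha=\mathcal F^{-1}d\mathcal F$. Let $\mathcal K=\ker\mathcal S$ and $\mathfrak k=\ker\mathcal S_*$.

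An element $\sum x_kt^k$ of $\g$ lies in $\g_\R$ exactly when $x_{-k}=-c^kx_k^*$ for all $k$. Hence
\begin{equation}\label{eq:split}
\g=\g_\R\oplus\mathfrak p,\qquad \mathfrak p=\{x\in\g_-:x_0=x_0^*\}.
\end{equation}
By the inverse function theorem, $\mathcal O=\Lambda_\R\Lambda_-$ is open in $\Lambda$, and its elements can locally be factorized smoothly. Since $\Lambda_\R\cap\Lambda_-=SU(2)$, there is a smooth map
\[
\Pi:\mathcal O\to\X,\qquad \Pi(FB)=\mathcal S(F)\,o\qquad(F\in\Lambda_\R,\ B\in\Lambda_-).
\]
The matrix $B_0^*B_0$ is also a well-defined smooth function on $\mathcal O$.

\begin{definition}
Let $\sigma$ be a function with values in $\mathcal A_-^2$, let $\vartheta$ be a scalar one-form, and let $\beta$ be a $\g_-$-valued one-form. We write
\[
\xi[\sigma,\vartheta,\beta]=t\,\sigma\sigma^\flat\vartheta+\beta .
\]
This form is a \emph{potential} on $M$ if $\sigma,\vartheta,\beta$ are holomorphic on $M$ and $\sigma_0,\vartheta$ have no zeros.
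\end{definition}

A solution of $d\Phi=\Phi\xi$ is defined on the universal cover. Deck transformations multiply it on the left by elements of $\Lambda$, which form its \emph{monodromy}.

\begin{proposition}[cf.~\cite{DPW,DH,DIK}]\label{prop:dpw}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\xi=\xi[\sigma,\vartheta,\beta]$ be a potential on $M$. Suppose that a solution $\Phi$ has values in $\mathcal O$ and monodromy in $\mathcal K$. Then $\Pi(\Phi)$ is an $H$-immersion of $M$. If $\Phi=FB$, its line element is
\begin{equation}\label{eq:metric}
2\,|B_0\sigma_0|^2\,|\vartheta| .
\end{equation}
\item[(ii)] Every $H$-immersion $f$ of $M$ arises in this way with $\sigma=e$. Moreover, $\Phi=FB$, where $B$ and the frame $\mathcal F=\mathcal S(F)$ are smooth and single-valued on $M$, and $B_0$ is upper triangular.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The highest term of $F^{-1}dF=B\xi B^{-1}-dB\,B^{-1}$ is $t\phi$, where $\phi=(B_0\sigma_0)(B_0\sigma_0)^\flat\vartheta$. Since $F^{-1}dF$ has values in $\g_\R$, it has the form~\eqref{eq:alpha}. It is flat, so $\mathcal S(F)$ is a frame of an $H$-immersion with line element $2\|\phi\|$. This immersion descends to $M$ because $\Pi$ is invariant under $\mathcal K$.

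(ii) Principal $SU(2)$-bundles and complex line bundles over $M$ are trivial. Hence $f$ has a frame $\mathcal F$ on $M$ for which $\phi$ is a multiple of $E$. Solve $dF=F\alpha$ in $\Lambda_\R$ with $\mathcal S(F)=\mathcal F$. The monodromy of $F$ lies in $\mathcal K$.

Let $a$ be the constant coefficient of $\alpha$. Flatness gives $d\phi+[a\wedge\phi]=0$, so $a^{0,1}$ is upper triangular. Thus $\alpha^{0,1}$ has values in the Lie algebra of the connected group
\[
\Lambda_\triangle=\{B\in\Lambda_-:B_0\text{ is upper triangular}\}.
\]
Extend $\alpha^{0,1}$ smoothly beyond $\partial M$. The equation $\bar\partial B+\alpha^{0,1}B=0$ has local solutions in $\Lambda_\triangle$, obtained from a Neumann series on small discs. They differ by holomorphic right factors and so define a holomorphic principal bundle. By Bungart's theorem~\cite{Bu}, such a bundle over an open Riemann surface is trivial whenever its structure group is a connected complex Banach Lie group. Hence there is a global solution $B$. The form $\xi=B^{-1}\alpha B+B^{-1}dB$ is flat and of type $(1,0)$, so it is holomorphic. Its highest term is $tB_0^{-1}\phi B_0=tE\vartheta$, where $\vartheta$ has no zeros.
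\end{proof}

Unipotent gauges like those in Remark~\ref{rem:end} correspond to umbilic surfaces.

\begin{example}[Umbilic discs]\label{ex:disc}
For $|w|\le1/2$ and $\mu=1+c|w|^2\in[3/4,5/4]$, we have the factorization
\[
1+twE=\frac1{\sqrt\mu}\begin{pmatrix}1&tw\\-c\bar w/t&1\end{pmatrix}\cdot
\frac1{\sqrt\mu}\begin{pmatrix}1&0\\c\bar w/t&\mu\end{pmatrix}\in\Lambda_\R\Lambda_- .
\]
Here $B_0^*B_0\ge3/4$. By Proposition~\ref{prop:dpw}, the map $w\mapsto\Pi(1+twE)$ is an $H$-immersion with line element $2|dw|/\mu$. Its Gaussian curvature is $c=H^2+\kappa$, so it is totally umbilic. Conjugation by $SU(2)$ gives the same statements for $1+tw\,vv^\flat$ with $|v|=1$. The map sending $v$ to the unit normal at $w=0$ is the Hopf fibration.

Let $\mathbf n$ be a unit vector at $x\in\X$, and consider the umbilic surface through $x$ that is normal to $\mathbf n$ and has mean curvature vector $H\mathbf n$ there. For $0<r\le1/2$, let $D_r(\mathbf n)$ be its closed intrinsic disc of radius $r$ about $x$. This is an isometric copy of the image of $\{|w|\le s\}$, where
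\begin{equation}\label{eq:rs}
r=\int_0^s\frac{2\,du}{1+cu^2},\qquad\text{so that}\qquad \frac{3r}8\le s\le\frac12 .
\end{equation}
\end{example}

\section{Superposition principle along the boundary}\label{sec:boundary}
In this section, we deform a potential by a formula resembling~\eqref{eq:super} and follow its solution by means of~\eqref{eq:gauge}. The deformation is large near the boundary and small in the interior. We first show that its effect on the monodromy can be corrected.

\subsection{Closing the periods}
Fix $p_0\in M^\circ$. A \emph{skeleton} of $M$ is a deformation retract $\Gamma\subset M^\circ$ consisting of piecewise smooth Jordan curves $\gamma_1,\dots,\gamma_m$ that meet only at $p_0$. If $M$ is a disc, then $\Gamma=\{p_0\}$. We identify one-forms with functions by dividing by a fixed holomorphic one-form without zeros. Every continuous function on $\Gamma$ is a uniform limit of holomorphic functions on $M$.

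The following lemma combines the period-dominating families of~\cite{AFL} with the implicit function theorem in a loop algebra, as used by Traizet~\cite{Tr}.

\begin{lemma}\label{lem:periods}
Let $u_0=(e,\vartheta,\beta)$ be continuous data on $\Gamma$, where $\vartheta$ has no zeros. Suppose that a solution $\Phi$ for $\xi[u_0]$ along $\Gamma$ has values in $\mathcal O$ and monodromy in $\mathcal K$. Then there are holomorphic functions $b_j$ and one-forms $\omega_j$ on $M$ with the following property. For all continuous data $u=(\sigma',\vartheta',\beta')$ uniformly close to $u_0$ on $\Gamma$, there are $x_j(u)\in\C^2$ and $y_j(u)\in\g_-$ such that the solution for
\begin{equation}\label{eq:corrected}
\xi\Bigl[\sigma'+\sum_{j=1}^mb_jx_j,\ \vartheta',\ \beta'+\sum_{j=1}^m\omega_jy_j\Bigr]
\end{equation}
with initial value $\Phi(p_0)$ has monodromy in $\mathcal K$. The maps $x_j,y_j$ are smooth and vanish at $u_0$.
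\end{lemma}
\begin{proof}
Let $\mathfrak b$ be the space of upper triangular traceless matrices, and let $\mathfrak b'\subset\mathfrak b$ consist of those with real diagonal. By~\eqref{eq:sym}, $\mathcal S_*$ maps
\[
\{a+tb-ct^{-1}b^*:a\in\su,\ b\in\mathfrak b'\}
\]
isomorphically onto the Lie algebra of $\mathcal G$. With~\eqref{eq:split}, this gives $\g=(t\mathfrak b'+\g_-)\oplus\mathfrak k$. Hence the projection of $V=t\mathfrak b+\g_-$ to the real Banach space $\g/\mathfrak k$ has a bounded right inverse.

Choose a smooth point $p_j\ne p_0$ of $\gamma_j$, and write $\Phi(p_j)=FB$. After moving a factor in $SU(2)$, we may assume that $B_0$ is upper triangular. Conjugation by $B$ preserves $V$, and conjugation by $F$ preserves $\mathfrak k$. Moreover, $x\mapsto ex^\flat+xe^\flat$ is an isomorphism from $\C^2$ onto $\mathfrak b$. Therefore
\[
L_j:\C^2\times\g_-\to\g/\mathfrak k,\qquad
L_j(x,y)=\Phi(p_j)\bigl(t(ex^\flat+xe^\flat)+y\bigr)\Phi(p_j)^{-1}\bmod\mathfrak k,
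\]
has a bounded real-linear right inverse $R_j$.

For $a\in(\g/\mathfrak k)^m$, put $(x_j,y_j)=R_ja_j$ in~\eqref{eq:corrected}. Let $\mathcal M_k(u,a)$ be the monodromy along $\gamma_k$, and define near $(u_0,0)$ the smooth map
\[
\mathcal P(u,a)=\Bigl(\log\bigl(\mathcal M_k(u,a)\mathcal M_k(u_0,0)^{-1}\bigr)\bmod\mathfrak k\Bigr)_{k=1}^m .
\]
Where $\mathcal P$ vanishes, every $\mathcal M_k$ lies in $\mathcal K$. The derivative of its $k$th component at $(u_0,0)$ in the direction $a$ is
\[
\sum_j\int_{\gamma_k}\Phi\bigl(t(ex_j^\flat+x_je^\flat)\,b_j\vartheta+y_j\,\omega_j\bigr)\Phi^{-1}\bmod\mathfrak k .
\]
Take a continuous nonnegative density of integral one, supported on a short arc of $\gamma_j$ about $p_j$. Choose $b_j$ and $\omega_j$ so that both $b_j\vartheta$ and $\omega_j$ approximate it uniformly on $\Gamma$. If the arcs are short enough and the approximations close enough, then $\partial_a\mathcal P(u_0,0)$ is within $1/2$ of the identity in operator norm. The implicit function theorem now gives the assertion.
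\end{proof}

\subsection{The boundary of the superposed surface}
For an immersion $f$ of $M$, let $\rad(f)$ be the distance from $p_0$ to $\partial M$ in the induced metric.

\begin{theorem}\label{thm:boundary}
Let $f:M\to\X$ be an $H$-immersion, and let $\mathbf n$ be a continuous unit vector field along $f|_{\partial M}$. Let $0<r\le1/2$ and $\varepsilon>0$. Then there are a collar $A$ of $\partial M$, a retraction $p\mapsto p'$ of $A$ onto $\partial M$ that moves points by less than $\varepsilon$, and an $H$-immersion $\hat f:M\to\X$ such that:
\begin{enumerate}
\item[(a)] $\hat f$ is $\varepsilon$-close to $f$ in $C^1$ on $M\setminus A$;
\item[(b)] $\dist\bigl(\hat f(p),D_r(\mathbf n(p'))\bigr)<\varepsilon$ for $p\in A$;
\item[(c)] $\dist\bigl(\hat f(p),\partial D_r(\mathbf n(p))\bigr)<\varepsilon$ for $p\in\partial M$;
\item[(d)] $\rad(\hat f)>\rad(f)+r/4$.
\end{enumerate}
\end{theorem}
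\begin{proof}
Take $\xi=\xi[e,\vartheta,\beta]$, $\Phi=FB$ and $\mathcal F$ from Proposition~\ref{prop:dpw}(ii), and take $s$ from~\eqref{eq:rs}. By a theorem of Ahlfors~\cite{Ah}, there is a nonconstant holomorphic function $\zeta$ on $M$ with $|\zeta|=1$ on $\partial M$. Then $|\zeta|<1$ on $M^\circ$, and $d\zeta\ne0$ on $\partial M$ by the Hopf lemma. Near $\partial M$, the function
\[
\chi=\zeta\vartheta/d\zeta
\]
is holomorphic and has no zeros.

\smallskip
\emph{Choice of the spinor.}
The Hopf fibration is trivial over each boundary circle. By Example~\ref{ex:disc}, there is thus a continuous map $v:\partial M\to\C^2$ with $|v|=1$ and
\begin{equation}\label{eq:discs}
D_r(\mathbf n(p))=\bigl\{\mathcal F(p)\,\Pi\bigl(1+tw\,v(p)v(p)^\flat\bigr):|w|\le s\bigr\}.
\end{equation}
After an arbitrarily small change of $v$ and $\mathbf n$, we may assume that $\det(e,v)$ has no zeros. Since $B_0$ is upper triangular, $\det(e,B_0^{-1}v)$ has no zeros either.

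Let $\delta>0$ be small. By the Runge--Mergelyan theorem, we approximate $(s/|\chi|)^{1/2}B^{-1}v$ on $\partial M$ by a meromorphic map $\tau:M\to\mathcal A_-^2$ whose only pole is at a zero of $\zeta$. Put
\[
\nu=\chi\,\tau\tau^\flat .
\]
For $q<1$ close to $1$, the set $A=\{|\zeta|\ge q\}$ is a collar disjoint from a fixed skeleton $\Gamma$. It retracts onto $\partial M$ along the \emph{radial arcs}, on which $\arg\zeta$ is constant. Choosing first $\tau$ and then $q$, we arrange that on $A$
\begin{equation}\label{eq:choice}
\Bigl\|B\nu B^{-1}-s\frac{\chi}{|\chi|}\,v(p')v(p')^\flat\Bigr\|<\delta,\qquad
|\chi|\,|B_0\tau_0|^2\ge\frac89s,\qquad
\det(e,\tau_0)\ne0 .
\end{equation}
We also require that $p'$ and $\mathcal F(p')$ be $\delta$-close to $p$ and $\mathcal F(p)$. One further condition on $q$ appears at the end of the proof.

\smallskip
\emph{The new potential.}
For large $N$, the map $\sqrt{2N}\,\zeta^N\tau$ is holomorphic on $M$, and it tends to zero uniformly on $\{|\zeta|\le q\}$. Lemma~\ref{lem:periods} gives holomorphic corrections $x_N$ and $y_N$, tending to zero uniformly on $M$, such that the following holds. For
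\begin{equation}\label{eq:new}
\hat\sigma=e+x_N+\sqrt{2N}\,\zeta^N\tau,\qquad
\hat\xi=\xi[\hat\sigma,\vartheta,\beta+y_N],
\end{equation}
the solution $\hat\Phi$ with $\hat\Phi(p_0)=\Phi(p_0)$ has monodromy in $\mathcal K$. For large $N$, the vector $\hat\sigma_0$ has no zeros. Indeed, it tends to $e$ outside $A$, while $\det(\hat\sigma_0,\tau_0)=\det(e+x_N,\tau_0)\ne0$ on $A$. Hence $\hat\xi$ is a potential.

\smallskip
\emph{The superposition identity.}
On $A$, put $C=\zeta^{2N}\nu$. This matrix is bounded independently of $N$. Since $\nu^2=0$, we have $\nu C=0$ and $(1-tC)^{-1}=1+tC\in\Lambda$. Expanding~\eqref{eq:new} gives
\[
\hat\xi=\xi+t\nu\,d(\zeta^{2N})+\mathcal E,\qquad
\|\mathcal E\|\le\bigl(K\sqrt N\,|\zeta|^N+o(1)\bigr)|d\zeta| .
\]
Here $K$ denotes constants independent of $N$, and $o(1)$ tends to zero uniformly as $N\to\infty$. The term $t\nu\,d(\zeta^{2N})$, which has size $N$, cancels in the defect~\eqref{eq:defect}:
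\[
\mathcal D(\xi,\hat\xi,C)=\mathcal E\,(1-tC)+t[C,\xi]-t\zeta^{2N}d\nu .
\]
Therefore, along every radial arc,
\begin{equation}\label{eq:small}
\int\|\mathcal D\|\le K\int_q^1\sqrt N\,u^N\,du+o(1)\le\frac K{\sqrt N}+o(1).
\end{equation}

Join $p_0$ to each point of $M$ by a path of uniformly bounded length in $\{|\zeta|\le q\}$, followed by a radial arc if the point lies in $A$. We evaluate $\Phi$, $\hat\Phi$ and $F$ by continuation along these paths. Then $\Phi^{\pm1}$ and $F^{\pm1}$ are bounded. On $\{|\zeta|\le q\}$, we have $\hat\xi\to\xi$ uniformly, so $\hat\Phi\to\Phi$ in $C^1$. On $A$, the function $Y=\hat\Phi(1-tC)\Phi^{-1}$ tends to $1$ along $|\zeta|=q$. By~\eqref{eq:gauge}, it satisfies
\[
dY=Y\,\Phi\,(1+tC)\,\mathcal D\,\Phi^{-1}.
\]
Gronwall's inequality and~\eqref{eq:small} show that $Y\to1$ uniformly on $A$. Thus
\begin{equation}\label{eq:asymptotic}
\hat\Phi=Y\,\Phi\,(1+tC)=FZB,\qquad Z=(F^{-1}YF)\,(1+t\zeta^{2N}B\nu B^{-1}).
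\end{equation}

\smallskip
\emph{Position of the new surface.}
By~\eqref{eq:choice}, $Z(p)$ is within $\rho\delta+o(1)$ of
\[
1+tw\,v(p')v(p')^\flat,\qquad w=s\,\zeta^{2N}\chi/|\chi| .
\]
Here $|w|\le s$, with equality on $\partial M$. By Example~\ref{ex:disc}, these loops lie in a fixed compact subset of the open set $\mathcal O$. Hence, for small $\delta$ and large $N$, the solution $\hat\Phi$ has values in $\mathcal O$ along all the chosen paths. Since its monodromy lies in $\mathcal K\subset\Lambda_\R$, the same is true on the whole universal cover. By Proposition~\ref{prop:dpw}(i), $\hat f=\Pi(\hat\Phi)$ is an $H$-immersion of $M$, and it satisfies~(a) for large $N$. On $A$, we have $\hat f=\mathcal F\,\Pi(Z)$. Comparison with~\eqref{eq:discs} gives~(b) and~(c) for small $\delta$ and large $N$.

\smallskip
\emph{Intrinsic radius.}
Write $Z=F'B'$ with $F'\in\Lambda_\R$ and $B'\in\Lambda_-$. By Example~\ref{ex:disc}, $(B_0')^*B_0'\ge2/3$ for small $\delta$ and large $N$. We combine~\eqref{eq:metric}, \eqref{eq:rs} and~\eqref{eq:choice} with the inequality $|a+b|^2\ge\frac34|a|^2-3|b|^2$. The line element of $\hat f$ on $A$ is then
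\[
2|B_0'B_0\hat\sigma_0|^2|\vartheta|
\ge\frac43|B_0\hat\sigma_0|^2|\vartheta|
\ge\Bigl(\frac r3\cdot2N|\zeta|^{2N-1}-K_1\Bigr)|d\zeta| .
\]
Here $K_1$ is a bound for $16\|B_0\|^2|\vartheta/d\zeta|$ on a fixed collar, so it depends on neither $q$ nor $N$. The line element also dominates the positive part of the last expression, and $|d\zeta|\ge\bigl|d|\zeta|\bigr|$. Hence every path crossing $A$ has length at least
\[
\frac r3(1-q^{2N})-K_1(1-q).
\]
Let $\ell_q$ be the distance from $p_0$ to $A$ in the metric of $f$. Before it first meets $A$, a path from $p_0$ has length at least $\ell_q-o(1)$ in the metric of $\hat f$. Since $\ell_q\to\rad(f)$ as $q\to1$, we may choose $q$, before $N$, so that $\ell_q-K_1(1-q)>\rad(f)-r/24$. Then~(d) holds for large $N$.
\end{proof}

\begin{remark}[Comparison with~\cite{TY} and~\cite{AF}]
The spinor~\eqref{eq:new} has the form~\eqref{eq:super}, with the peak function $\sqrt{2N}\zeta^N$ in place of $h$. It is not an exact Darboux transform, since it changes the Hopf differential, but~\eqref{eq:asymptotic} shows that the superposition identity survives in the limit. Peak functions of this kind were introduced into the spinor representation of null curves in $\C^3$ by Alarc\'on and Forstneri\v c~\cite{AF}. In that setting the new curve is found by a single integration. The gauge identity takes the place of that integration for the noncommutative system $d\Phi=\Phi\xi$.
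\end{remark}

\section{Complete examples}\label{sec:examples}
We now iterate Theorem~\ref{thm:boundary}. The inductions follow the Euclidean schemes of~\cite{Na,ADFL,AFL}. We repeatedly use the fact that an immersion which is locally a $C^1$ limit of $H$-immersions is again an $H$-immersion. Indeed, it is a conformal $C^1$ weak solution of the $H$-surface system, and hence smooth.

\subsection{The Calabi--Yau property}
The first lemma uses Nadirashvili's observation that orthogonal displacements add up quadratically.

\begin{lemma}\label{lem:long}
Let $f:M\to\X$ be an $H$-immersion, let $Q\subset M^\circ$ be compact, and let $\varepsilon,L>0$. Then there is an $H$-immersion $\hat f$ of $M$ with $\rad(\hat f)>L$ that is $\varepsilon$-close to $f$, both uniformly on $M$ and in $C^1$ on $Q$.
\end{lemma}
\begin{proof}
Let $x,y\in\X$ with $\dist(x,y)\le1$, and let $0<r\le1/2$. Let $\mathbf n$ be a unit vector at $x$ such that the component of $\exp_x^{-1}y$ orthogonal to $\mathbf n$ has length at most $r$. Since $\kappa\le1$, the function $\dist(\cdot,y)^2$ is smooth on $D_r(\mathbf n)$. Its derivative at $x$ in any unit direction tangent to this disc is at most $2r$. Taylor's formula along the geodesics of the disc gives
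\begin{equation}\label{eq:pyth}
\dist(x',y)^2\le\dist(x,y)^2+K_0r^2\qquad\bigl(x'\in D_r(\mathbf n)\bigr),
\end{equation}
where $K_0>0$ depends only on $H$ and $\kappa$.

Choose an integer $n$ so large that $r=4L/n$ satisfies $r\le1/2$ and $2K_0nr^2<\min(1,\varepsilon^2)$. Starting from $f_0=f$, we construct $H$-immersions $f_k$, $k\le n$, with
\[
\max_M\dist(f_k,f)^2\le2K_0kr^2,\qquad \rad(f_k)>kr/4 .
\]
Given $f_k$, consider the vector field $\exp_{f_k(p)}^{-1}f(p)$ along $\partial M$. Since $\partial M$ is one-dimensional, this field is within $r$ of a continuous field without zeros. Let $\mathbf n$ be the normalization of the latter, and apply Theorem~\ref{thm:boundary} to $f_k$ to obtain $f_{k+1}$. By~(a), (b) and~\eqref{eq:pyth}, the first inequality holds for $k+1$ if the error in that theorem is small enough. The second follows from~(d). We may also assume that the collar misses $Q$, and that $f_{k+1}$ is $(\varepsilon/n)$-close to $f_k$ in $C^1$ on $Q$. Then $\hat f=f_n$ has the required properties.
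\end{proof}

To obtain Jordan curves, we need a general position statement.

\begin{lemma}\label{lem:general}
Every $H$-immersion $f$ of $M$ is a $C^1$ limit of $H$-immersions that are injective on $\partial M$.
\end{lemma}
\begin{proof}
Use the notation of Proposition~\ref{prop:dpw}(ii). Let $U$ be a finite-dimensional real space of holomorphic maps $M\to\C^2$. For small $u\in U$, apply Lemma~\ref{lem:periods} to $(e+u,\vartheta,\beta)$. Since $\mathcal O$ is open, this gives a smooth family of $H$-immersions $f_u$ with $f_0=f$. The derivative of the correction terms in the direction $u$ is bounded on $M$ by a constant times $\sup_\Gamma|u|$. This constant does not depend on $U$.

Let $p_1\ne p_2$ be boundary points with $f(p_1)=f(p_2)$. Join them to $p_0$ by arcs $\ell_1,\ell_2$ that meet each other and $\Gamma$ only at $p_0$. Take a continuous nonnegative density of integral one, supported on a short subarc of $\ell_2$ near $p_2$. By the Runge--Mergelyan theorem, there is a holomorphic function $b$ on $M$ such that $b\vartheta$ approximates this density on $\Gamma\cup\ell_1\cup\ell_2$.

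Consider the direction $u=bx$, where $x\in\C^2$ and $|x|\le1$. Since $\dot\Phi\Phi^{-1}=\int_{p_0}\Phi\dot\xi\Phi^{-1}$, the variation $\Phi^{-1}\dot\Phi$ is as close as we wish to $0$ at $p_1$, and to $t(ex^\flat+xe^\flat)$ at $p_2$. By~\eqref{eq:sym}, the latter element moves $f(p_2)$ with velocity
\[
\mathcal F_*\,\ii(m+m^*),\qquad m=B_0(ex^\flat+xe^\flat)B_0^{-1}.
\]
These matrices $m$ span $\mathfrak b$, so the velocities span $T_{f(p_2)}\X$. Thus, if $U\supset b\,\C^2$, the map $u\mapsto(f_u(p_1),f_u(p_2))$ is transverse to the diagonal of $\X\times\X$ at $u=0$.

Since $f$ is an immersion, the set of such pairs $(p_1,p_2)$ is compact. Hence one space $U$ serves for all of them. For small $u$, every double point of $f_u|_{\partial M}$ is close to one of these pairs. By Sard's theorem, for almost every small $u$ the map $(p_1,p_2)\mapsto(f_u(p_1),f_u(p_2))$ on pairs of distinct boundary points is transverse to the diagonal. Its domain has dimension two and the diagonal has codimension three, so $f_u$ is injective on $\partial M$.
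\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:CY}
Let $H^2+\kappa\ne0$, and let $f:M\to\X$ be an $H$-immersion of a compact bordered Riemann surface. Then $f$ is a uniform limit of continuous maps $\tilde f:M\to\X$ such that $\tilde f|_{M^\circ}$ is a complete $H$-immersion and $\tilde f|_{\partial M}$ is injective. In particular, $\mathbb H^3$ and $\mathbb S^3$ have the Calabi--Yau property.
\end{theorem}
\begin{proof}
Let $\varepsilon_0>0$, $f_0=f$ and $Q_0=\{p_0\}$. Suppose that $f_{j-1}$, $Q_{j-1}$ and $\varepsilon_{j-1}$ have been chosen. Lemmas~\ref{lem:long} and~\ref{lem:general} give an $H$-immersion $f_j$ that is injective on $\partial M$ and has $\rad(f_j)>j$. We take it $\varepsilon_{j-1}$-close to $f_{j-1}$, uniformly on $M$ and in $C^1$ on $Q_{j-1}$.

Choose a compact domain $Q_j\subset M^\circ$ that contains $Q_{j-1}$ and all points at distance at least $1/j$ from $\partial M$. Take it so large that $\partial Q_j$ has distance greater than $j$ from $p_0$ in the metric of $f_j$. Then choose $0<\varepsilon_j<\varepsilon_{j-1}/2$ so that every map $2\varepsilon_j$-close to $f_j$, uniformly on $M$ and in $C^1$ on $Q_j$, has the following properties:
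\begin{itemize}
\item it is an immersion on $Q_j$;
\item in its metric, $\partial Q_j$ has distance greater than $j$ from $p_0$;
\item it separates any two points of $\partial M$ whose distance in $M$ is at least $1/j$.
\end{itemize}
The sequence $f_j$ converges uniformly on $M$ and locally in $C^1$ on $M^\circ$. Its limit is $2\varepsilon_0$-close to $f$ and has these three properties for every $j$.
\end{proof}

\begin{corollary}\label{cor:bounded}
For every compact bordered Riemann surface $M$, every ball of $\X$ contains the image of a complete $H$-immersion of $M^\circ$ bounded by disjoint Jordan curves. In particular, $\mathbb H^3$ contains complete bounded minimal surfaces of every bordered conformal type.
\end{corollary}
\begin{proof}
By the theorem of Gunning and Narasimhan~\cite{GN}, there is a holomorphic immersion $w:M\to\C$. For small $\delta>0$, the map $\Pi(1+t\delta wE)$ is an $H$-immersion of $M$ into a small ball about $o$. Move it into the given ball by an isometry and apply Theorem~\ref{thm:CY}.
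\end{proof}

\subsection{Proper immersions}
A different choice of the discs drives the boundary to infinity.

\begin{theorem}\label{thm:proper}
Let $\kappa\le0$ and $H^2+\kappa\ne0$. Every $H$-immersion $f:M\to\X$ can be approximated on compact subsets of $M^\circ$ by proper $H$-immersions $M^\circ\to\X$. In particular, the interior of every compact bordered Riemann surface admits a proper conformal minimal immersion into $\mathbb H^3$.
\end{theorem}
\begin{proof}
Let $\varrho$ be the distance from a point of $\X\setminus f(\partial M)$. At a point $x$ with $\varrho(x)>0$, take $\mathbf n=\nabla\varrho$ if $H\ge0$, and $\mathbf n=-\nabla\varrho$ otherwise. Then $D_{1/2}(\mathbf n)$ lies in the closed outer half-space of the totally geodesic plane through $x$ normal to $\nabla\varrho$. Since $\kappa\le0$, triangle comparison gives
\[
\varrho(x')^2\ge\varrho(x)^2+\dist(x,x')^2\qquad\bigl(x'\in D_{1/2}(\mathbf n)\bigr).
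\]
On the boundary of the disc, $\dist(x,x')$ equals a constant $d_0>0$ that depends only on $H$ and $\kappa$.

Let $Q\subset M^\circ$ be compact, and suppose that $\varrho\circ f>a\ge0$ on $\overline{M\setminus Q}$. Apply Theorem~\ref{thm:boundary} with this field $\mathbf n$, with $r=1/2$ and with small $\varepsilon$. By~(a) and~(b), the inequality on $\overline{M\setminus Q}$ persists. By~(c), the minimum of $\varrho^2$ on the boundary grows by at least $d_0^2/2$. After finitely many steps, we also have $\varrho>a+1$ on the boundary, and the total change on $Q$ is arbitrarily small in $C^1$.

We thus obtain $H$-immersions $f_j$ and an exhaustion of $M^\circ$ by compact domains $Q_j$, with $f_0=f$ and $Q_0$ as large as we wish, such that
\[
\varrho\circ f_j>j\quad\text{and}\quad\varrho\circ f_{j+1}>j\qquad\text{on }\overline{M\setminus Q_j}.
\]
Take $f_{j+1}$ sufficiently close to $f_j$ in $C^1$ on $Q_j$. The limit is then an $H$-immersion of $M^\circ$ with $\varrho>j-1$ on $Q_{j+1}\setminus Q_j$, so it is proper. For the last assertion, start from the immersion in the proof of Corollary~\ref{cor:bounded}.
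\end{proof}

\subsection{Arbitrary open surfaces}
To pass from bordered to open surfaces, we need an approximation theorem of Runge type.

\begin{lemma}\label{lem:runge}
Let $M$ be a smoothly bounded compact domain in the interior of a compact bordered Riemann surface $M'$. Suppose that $M'$ deformation retracts onto $S$, where either $S=M$, or $S=M\cup\ell$ for a smooth arc $\ell$ attached transversally at both ends. Let $f:M\to W$ be an $H$-immersion into a connected open set $W\subset\X$.
\begin{enumerate}
\item[(i)] On $M$, the map $f$ is a $C^1$ limit of $H$-immersions of neighbourhoods of $S$ into $W$.
\item[(ii)] If $c=1$, it is also a $C^1$ limit of $H$-immersions of $M'$ into $\X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\mathcal F$, $B$ and $\xi=\xi[e,\vartheta,\beta]$ from Proposition~\ref{prop:dpw}(ii). We first extend these data over $\ell$, if it is present. Near the ends of $\ell$, extend $f$ smoothly as an immersed surface, together with a frame whose translation form $\theta$ is off-diagonal. Continue $f$ along $\ell$ as an immersed curve in $W$. At each point of this curve, the frames in which its velocity is off-diagonal form a torus. As this torus is connected, $\mathcal F$ extends over $\ell$ with $\theta=\ii(\phi+\phi^*)$, where $\phi$ is a nowhere zero multiple of $E$.

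Extend $B$ smoothly over $\ell$ in the connected group $\Lambda_\triangle$. Along $\ell$, define $\alpha$ by~\eqref{eq:alpha} and put $\xi=B^{-1}\alpha B+B^{-1}dB$. Then $\xi=\xi[e,\vartheta,\beta]$ with continuous data on $S$, and $\vartheta$ has no zeros. The solution $\Phi=FB$ has values in $\mathcal O$. Its monodromy lies in $\mathcal K$, because $\mathcal S(F)=\mathcal F$ is single-valued on $S$.

Every homotopy class of maps from an open Riemann surface to $\C^*$ contains a holomorphic map. We may therefore write $\vartheta=e^\psi\vartheta'$ on $S$, where $\vartheta'$ is holomorphic and has no zeros on $M'$. Approximate $\psi$ and $\beta/\vartheta'$ on $S$ by holomorphic functions on $M'$. Then correct the periods by Lemma~\ref{lem:periods}, using a skeleton of $M'$ contained in $S$. The corrections tend to zero uniformly on $M'$. We obtain potentials on $M'$ that converge to $\xi$ uniformly on $S$, and whose solutions $\Phi_N$ have monodromy in $\mathcal K$. For large $N$, the solution $\Phi_N$ has values in $\Pi^{-1}(W)$ over $S$, and hence over a neighbourhood of $S$. This proves~(i).

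For~(ii), it suffices to show that $\mathcal O=\Lambda$ when $c=1$. By the Iwasawa decomposition~\cite[Theorem~8.1.1]{PS}, every $\Phi\in\Lambda$ is a product $FB$ of smooth loops on $|t|=1$, where $F$ has values in $SU(2)$ and $B$ extends holomorphically to $1<|t|\le\infty$. The Laurent series of $F=\Phi B^{-1}$ converges absolutely on $|t|=\rho$. Since $F$ has values in $SU(2)$, its coefficients of $t^k$ and $t^{-k}$ have equal norms. Hence $F\in\Lambda_\R$ and $B\in\Lambda_-$.
\end{proof}

\begin{theorem}\label{thm:open}
Let $R$ be a connected open Riemann surface.
\begin{enumerate}
\item[(i)] If $H^2+\kappa\ne0$, then every ball of $\X$ contains a complete immersed surface of constant mean curvature $H$ that is diffeomorphic to $R$.
\item[(ii)] If $H^2+\kappa>0$, then $R$ admits a complete conformal immersion into $\X$ with constant mean curvature $H$.
\end{enumerate}
\end{theorem}
\begin{proof}
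Choose an exhaustion $M_0\subset M_1\subset\cdots$ of $R$ by connected compact domains such that $M_0$ is a disc and each consecutive pair is as in Lemma~\ref{lem:runge}; see~\cite{AL,AFL}. Let $f_0$ map $M_0$ conformally onto a small umbilic disc.

For~(ii), suppose that $f_{j-1}$ has been defined on $M_{j-1}$. Lemma~\ref{lem:runge}(ii), followed by Lemma~\ref{lem:long}, gives an $H$-immersion $f_j$ of $M_j$ with $\rad(f_j)>j$ that is arbitrarily close to $f_{j-1}$ in $C^1$ on $M_{j-1}$. Choose the errors as in the proof of Theorem~\ref{thm:CY}. The limit is a complete $H$-immersion of $R$.

For~(i), let $W$ be a ball whose closure lies in the given ball, and take $f_0$ with image in $W$. We repeat the argument with Lemma~\ref{lem:runge}(i), keeping all images in $W$. That lemma gives an $H$-immersion of a thin regular neighbourhood of $S$. We identify this neighbourhood with $M_j$ by a diffeomorphism that is the identity on $M_{j-1}$, and extend the resulting complex structure smoothly to $M_{j+1}$. The complex structure on $M_{j-1}$ is unchanged. Thus the limit is a complete $H$-immersion into $\overline W$ for some complex structure on $R$.
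\end{proof}

\begin{remark}[The sign of $H^2+\kappa$]
Theorem~\ref{thm:open}(ii) cannot hold when $H^2+\kappa<0$. In that case the Gaussian curvature of an $H$-immersion is at most $H^2+\kappa$, so the Ahlfors--Schwarz lemma excludes $R=\C$.
\end{remark}

\end{document}
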